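\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\partn}[1]{\par\smallskip\noindent\textbf{#1.}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\fc{\mathfrak{c}}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\hF{\widehat{F}}
\def\trapp{\mathbf{U}}
\def\sing{\mathbf{o}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\Div{div}

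\begin{document}
\title{Ergodic theory of wild Lorenz like attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bam\'on, Kiwi and Rivera-Letelier constructed robust singular attractors with persistent homoclinic tangencies. They asked whether these flows have a physical measure, and whether the planar map $z \mapsto z^2/|z|+1$ underlying their construction is ergodic. We answer both questions. In a $C^1$ open set of these flows, every $C^2$ vector field has a unique physical measure. It is supported on the whole attractor, has two positive Lyapunov exponents, and mixes exponentially. The planar map is conservative and exact, and its occupation times obey the same limit law as those of planar Brownian motion.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

The Lorenz attractor~\cite{L} is the basic example of a robust attractor in which regular orbits accumulate on a singularity. Its statistical behavior is well understood. It carries a \emph{physical measure}, that is, an invariant probability describing the time averages of a set of initial conditions of positive volume~\cite{Tu,APPV}, and this measure mixes exponentially~\cite{AV,AM1}. Physical measures also exist for the higher dimensional Lorenz attractors of~\cite{BPV} and, more generally, for sectional hyperbolic attractors~\cite{LY}. These results rest on uniform expansion transverse to the flow and to the stable foliation, a property that excludes homoclinic tangencies.

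In higher dimensions robustness does not imply such expansion. Following an example of Turaev and Shil'nikov~\cite{TS}, Bam\'on, Kiwi and Rivera-Letelier~\cite{BKR} constructed, in each dimension $d \ge 5$, robust singular attractors containing a \emph{wild} hyperbolic set, one whose stable and unstable manifolds have tangencies that no small perturbation removes. Their vector fields $X_{\la,\mu}$ have a trapping region $\trapp$ and a singularity with eigenvalues $\sigma$, $-\mu$ and $-\eta$. For $\mu=\sigma$ the flow reduces to the planar map
$$
F_\la(z) = (1-\la+\la|z|)(z/|z|)^2+1,
$$
where $\la<1$ is close to~$1$. The limit map $G(z)=F_1(z)=z^2/|z|+1$ preserves Lebesgue measure. Two problems are posed in~\cite{BKR}: to find a physical measure for these flows, and to decide whether $G$ is ergodic.

In this article we solve both problems, and we show that the wild attractors mix as fast as the Lorenz attractor does. We denote by $X^t$ the flow of a vector field $X$ and by $\Lambda_X$ its maximal invariant set in $\trapp$.

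\begin{maintheorem}
Let $X_{\la,\mu}$ be the vector fields of~\cite{BKR}, with the choices specified in Subsection~\ref{ss-fields}. For every $\la\in(0,1)$ sufficiently close to~$1$ there is a $C^1$ open set $\cO$, containing $X_{\la,\mu}$ for all $\mu$ close to $\sigma$, such that every $C^2$ vector field $X\in\cO$ has an invariant probability $\nu_X$ with the following properties.
\begin{enumerate}
\item[1.] The forward orbit of Lebesgue almost every point of $\trapp$ is equidistributed with respect to $\nu_X$. The support of $\nu_X$ is $\Lambda_X$.
\item[2.] $\nu_X$ is a hyperbolic SRB measure with exactly two positive Lyapunov exponents.
\item[3.] There are $C,c>0$ such that for all Lipschitz functions $\varphi,\psi$ and all $t\ge0$,
$$
\left|\nu_X(\varphi\cdot\psi\circ X^t)-\nu_X(\varphi)\nu_X(\psi)\right|\le Ce^{-ct}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}.
$$
\item[4.] The map $X\mapsto\nu_X$ is continuous from the $C^2$ topology to the weak$^*$ topology.
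\end{enumerate}
\end{maintheorem}

By~\cite[Theorem~2.8]{BKR}, if $\mu<\sigma$ is close to $\sigma$ and $X$ is $C^1$ close to $X_{\la,\mu}$, then $\Lambda_X$ contains a wild hyperbolic set. So \emph{every manifold of dimension at least~$5$ carries a non-empty $C^1$ open set of vector fields, each of whose $C^2$ elements has an exponentially mixing wild singular attractor}. No parameters are excluded and no genericity is assumed.

The second problem has the following answer.

\begin{theorem}\label{t-G}
The map $G$ is conservative and exact, hence ergodic, with respect to Lebesgue measure. For every non-negative $\phi\in L^1(\C)$ with $\int\phi=1$, every absolutely continuous probability $\mathbb P$ and every $x\ge0$,
$$
\lim_{n\to\infty}\mathbb P\Big(\frac{\pi}{\log n}\sum_{k<n}\phi\circ G^k>x\Big)=e^{-x}.
$$
\end{theorem}

This is the law found by Kallianpur and Robbins for planar Brownian motion~\cite{KR}.

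\begin{remark}
The attractor of $F_\la$ has diameter of order $(1-\la)^{-1}$, and $F_\la$ is uniformly hyperbolic of saddle type outside a disc of radius of order $(1-\la)^{-1/2}$. This suggests a single positive exponent, but there are two. Note also that $\cO$ contains vector fields for which the weak contraction at the singularity is stronger than the expansion. We make no attempt to estimate how close to~$1$ the parameter $\la$ must be.
\end{remark}

\subsection{Strategy of the proof}
Put $\ep=1-\la$. Far from the origin, $F_\la$ roughly doubles the angle $\theta$ and adds $\cos2\theta-\ep r$ to the radius $r$. So $r$ should behave like the modulus of a planar Ornstein--Uhlenbeck process at scale $\ep^{-1/2}$. Radial vectors shrink by a proportion $\ep$ at each step. However, the polar frames centered at $0$ and at $1$ differ by an angle of order $1/r$, and this produces a gain of order $r^{-2}$. Since $r^{-2}$ is not locally integrable in the plane, the mean gain should be of order $\ep\log(1/\ep)$, which exceeds the loss.

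We turn this heuristic into an inequality stating that the inverse branches of $F_\la$ contract on average. This inequality survives $C^1$ perturbations of the vector field, and it gives a spectral gap on H\"older functions without any Markov structure. We then prove a general theorem: contraction on average, a fixed source with dense preimages and a non-integrability condition imply exponential mixing in continuous time. To verify the last two conditions for \emph{every} $C^2$ vector field in $\cO$, we steer an arbitrary open set into a region where the dynamics is close to $G$, and there we use the recurrence of $G$. So the solution of the second problem is part of the solution of the first.

\subsection{Notes and references}
Physical measures for non-uniformly expanding systems were constructed in~\cite{ABV}. Ara\'ujo, Salgado and Sousa~\cite{ASS} extended that theory to singular flows, including examples that are not sectional hyperbolic. There non-uniform expansion is a hypothesis, whereas for the flows of~\cite{BKR} it is the main point to be proved. These flows have been studied numerically through their planar model, see~\cite{HKO}. We know of no earlier proof of exponential mixing for a singular attractor with robust tangencies.

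Contraction on average is classical for iterated function systems~\cite{BDEG}. Related averaged conditions for smooth maps appear in~\cite{ACS,Ts2,An,COSY}. Our correctors are an instance of the perturbed test function method~\cite{PSV}. Section~\ref{s-mixing} follows Dolgopyat's scheme~\cite{D}, with cancellations obtained from transversality as in~\cite{Ts1,BE}, and Lemma~\ref{l-slopes} is an analogue of Guivarc'h's regularity of stationary measures~\cite{Gu}. Lemma~\ref{l-holonomy} is a variant of a result of Brown~\cite{Br}. Section~\ref{s-onto} uses the cone fields and an area argument of~\cite{BKR}, where the eventually onto property is proved for generic maps, together with an idea from~\cite{LP}.

\section{Statement of results}\label{s-statements}
We state the intermediate results in the order in which they are proved. Throughout, $\ep=1-\la$, $\jb{r}=(1+|r|^2)^{1/2}$, and $D(w,r)$ is the open disc of center $w$ and radius $r$. The letters $C$ and $c$ denote positive constants that may change from line to line.

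\subsection{Backward contraction on average}
Let $B\subset\C$ be a closed disc centered at $0$, let $B^*=B\setminus\{0\}$, and let $F:B^*\to B$ be a local diffeomorphism. We write $F(V)$ for $F(V\setminus\{0\})$. Put
$$
j_n=|\det DF^n|^{-1},\qquad \fc_n=\|(DF^n)^{-1}\|,\qquad \cL^n\phi(w)=\sum_{z\in B,\ F^n(z)=w}j_n(z)\phi(z).
$$
We call $j_n(z)$ the \emph{weight} of the preimage $z$. The operator $\cL$ preserves Lebesgue integrals and does not increase the $L^1$ norm.

\begin{definition}
The map $F$ is \emph{backward contracting on average}, with exponent $s>0$, if $\|\cL^n(\fc_n^s)\|_\infty\le Ce^{-cn}$ for all $n\ge1$.
\end{definition}

The map $F_\la$ sends $B_\la^*$ into $B_\la=\{|z|\le2/\ep\}$. The following result is proved in Section~\ref{s-average}. Theorem~\ref{t-G} is proved with the same tools in Section~\ref{s-G}.

\begin{theorem}\label{t-average}
There is $s\in(0,1/8)$ such that for every $\la<1$ close to~$1$ the map $F_\la:B_\la^*\to B_\la$ is backward contracting on average with exponent $s$.
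\end{theorem}

\subsection{Singular suspensions}
\begin{definition}
A \emph{singular suspension} on $B$ is a pair $(F,\tau)$ of $C^1$ maps, defined on $B'\setminus\{0\}$ for a larger open disc $B'$, with the following properties. The map $F$ is a local diffeomorphism whose image lies in a compact subset $K$ of the interior of $B$. The function $\tau$ satisfies $\inf\tau>0$ and $\tau(z)\to\infty$ as $z\to0$. Finally, with $\tau_n=\sum_{k<n}\tau\circ F^k$, there are $\alpha_0,\kappa\in(0,1]$ and $L\ge1$ such that:
\begin{enumerate}
\item[(S1)] If $z\in B$ is in the domain of $F^n$ and $t=\tau_n(z)$, then $F^n$ has an inverse branch $h$ on $D(F^n(z),e^{-Lt})$ sending $F^n(z)$ to $z$. The norms of $Dh$, $(Dh)^{-1}$ and $D(\tau_n\circ h)$, and the $\alpha_0$-H\"older constants of $Dh$ and $D(\tau_n\circ h)$, are at most $e^{Lt}$.
\item[(S2)] $\|\cL(e^{\kappa\tau})\|_\infty<\infty$.
\end{enumerate}
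\end{definition}

We denote by $S^t$ the suspension semiflow on $\{(z,u)\mid 0\le u<\tau(z)\}$, which is defined almost everywhere. For a repelling fixed point $p$, we denote by $W^u(p)$ the open set of points having a backward orbit converging to $p$. For $\gamma\in(0,1]$ and $\Phi\in L^1(\C\times\R)$ put
$$
|\Phi|_\gamma=\|\Phi\|_{L^1}+\sup_{h\ne0}|h|^{-\gamma}\|\Phi(\cdot+h)-\Phi\|_{L^1}.
$$
The next theorem is proved in Section~\ref{s-mixing}.

\begin{theorem}[Exponential mixing]\label{t-mixing}
Let $(F,\tau)$ be a singular suspension. Suppose that $F$ is backward contracting on average and has a repelling fixed point $p$ whose iterated preimages are dense in $B$.
\begin{enumerate}
\item[1.] There is a H\"older probability density $\varrho$, positive on $W^u(p)$, such that $\cL^n\phi\to\varrho\int\phi$ in $L^1$ for every $\phi\in L^1(B)$.
\item[2.] Suppose moreover that no continuous locally exact $1$-form $v$ on $W^u(p)$ satisfies $F^*v-v=d\tau$ on $W^u(p)\setminus\{0\}$. Put $\bar\tau=\int\tau\varrho$ and $d\bar\nu=\bar\tau^{-1}\varrho(z)\,dz\,du$. Then for each $\gamma$ there are $C,c>0$ such that
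$$
\Big|\iint\Phi(z,u)\Psi(S^{t+u}(z,0))\,dz\,du-\bar\nu(\Psi)\iint\Phi\Big|\le Ce^{-ct}|\Phi|_\gamma\|\Psi\|_\infty
$$
for all $\Phi$ supported in $K\times[0,\infty)$, all bounded measurable $\Psi$ and all $t\ge0$.
\end{enumerate}
\end{theorem}

\subsection{The vector fields}\label{ss-fields}
Put $X_\la=X_{\la,\sigma}$. The set $\cO$ will be a neighborhood of $X_\la$, so it contains $X_{\la,\mu}$ for $\mu$ close to $\sigma$. Let $Y$ be the product of the closed unit balls of $\C$ and $\R^{d-5}$, with coordinate $y=(y_1,y_2)$. By~\cite[Theorem~8.1]{BKR}, $X_\la$ has the following properties.
\begin{enumerate}
\item[(a)] It is smooth and points inward on the boundary of an open subset $\trapp$ of the solid torus of dimension $d$. Its only singularity $\sing$ has eigenvalues $\sigma,-\sigma,-\eta$, with multiplicities $2,1,d-3$.
\item[(b)] There are cross sections $\Sigma^u=B_\la\times Y$ and $\Sigma^s=\widetilde B_\la\times Y$, where $\widetilde B_\la$ is an annulus centered at $0$ of inner radius $\ep/2$. Each forward orbit in $\trapp$ meets $\Sigma^u$ or lies in $W^s_{loc}(\sing)$, and $W^s_{loc}(\sing)\cap\Sigma^u=\{0\}\times Y$.
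\item[(c)] With $T_\la(z)=(\ep+\la|z|)z/|z|$, the Poincar\'e maps from $\Sigma^u$ to $\Sigma^s$ and from $\Sigma^s$ to $\Sigma^u$ are
$$
(z,y)\mapsto(T_\la(z),\beta_0|z|^{\eta/\sigma}y),\qquad
(z,y)\mapsto\Big(G(z),\frac{z}{2|z|}+\beta_1\frac{|z|}{z}y_1,\beta_1y_2\Big).
$$
\end{enumerate}
Note that $F_\la=G\circ T_\la$. By construction, the second passage takes time~$1$.

The construction leaves some freedom. We take $\eta>2\sigma$, and we take $\beta=\beta_0\beta_1$ small depending on $\la$. We also choose the interpolations in~\cite[\S8.3]{BKR} so that, between $\Sigma^u$ and $\Sigma^s$, the vector field is a skew product, linear in $y$, over a three dimensional vector field. The explicit formulas given there for the passage near $\sing$ already have this form.

\subsection{Vector fields near $X_\la$}
For $X$ close to $X_\la$, let $\sing_X$ be the continuation of $\sing$ and let $\hF$ be the first return map to $\Sigma^u$. Put $B=\{|z|\le2/\ep-1/2\}$. In Section~\ref{s-reduction} we define a projection $\Pi$ along strong stable leaves and flow lines, a map $F$ with $\Pi\circ\hF=F\circ\Pi$, and a return time $\tau$. We prove the following two propositions in Sections~\ref{s-reduction} and~\ref{s-onto}. In both, $\la$ is close to~$1$ and $X$ is any $C^2$ vector field in a small $C^1$ neighborhood $\cO$ of $X_\la$.

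\begin{proposition}\label{p-reduction}
The pair $(F,\tau)$ is a singular suspension on $B$, and $F$ is backward contracting on average.
\end{proposition}

\begin{proposition}[Eventually onto property]\label{p-onto}
For every non-empty open set $V\subset B$, the set $U=\bigcup_{n\ge0}F^n(V)$ has the following properties.
\begin{enumerate}
\item[1.] $U$ contains $\{w\mid |w|\le100,\ |w-1|\ge1/2\}$.
\item[2.] If $x$ has an infinite backward orbit under $\hF$, then $\Pi(x)\in\overline U$.
\end{enumerate}
\end{proposition}

The Main Theorem is deduced in Section~\ref{s-main}.

\section{Contraction of inverse branches}\label{s-average}
In this section we prove Theorem~\ref{t-average}. We first bound $\fc_n$ by means of a scalar potential. We then find a supersolution for a limiting differential operator and correct it into one for the map.

\subsection{The turning of the polar frame}
Put
$$
q(z)=\frac{(\Im z)^2}{16(1+|z|^2)^2}.
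$$

\begin{lemma}\label{l-turning}
Let $\la\in(0,1]$, and let $z_1,\dots,z_n\ne0$ satisfy $F_\la(z_k)=z_{k-1}$. Then
$$
\fc_n(z_n)\le2\la^{-n}\exp\Big(-\sum_{k=1}^nq(z_k)\Big).
$$
\end{lemma}
\begin{proof}
The derivative of $F_\la$ sends the polar frame centered at $0$ to the polar frame centered at $1$. It multiplies radial vectors by $\la$ and angular vectors by $2(\ep+\la|z|)/|z|\ge2\la$. Let $R_\omega$ be the rotation of angle $\omega$ and let $S=\diag(1,2^{-1/2})$. Then
$$
DF_\la(z_k)^{-1}=\la^{-1}R_{\arg z_k}SD_kSR_{-\arg(z_{k-1}-1)},\qquad\|D_k\|\le1.
$$
Hence $\fc_n(z_n)\le\la^{-n}\prod_{k=1}^{n-1}\|SR_{\omega_k}S\|$, where $\omega_k=\arg z_k-\arg(z_k-1)$. Now
$$
\|SR_\omega S\|=\tfrac12\left(\tfrac94\cos^2\omega+2\sin^2\omega\right)^{1/2}+\tfrac14|\cos\omega|\le1-\tfrac18\sin^2\omega,
$$
and $\sin^2\omega_k=(\Im z_k)^2|z_k|^{-2}|z_k-1|^{-2}\ge8q(z_k)$. Finally, $e^{q(z_n)}\le2$.
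\end{proof}

\subsection{Averaging over the two preimages}
We identify radial functions on $\C$ with functions of the modulus. For $m\ge0$, a smooth radial function $f$ has \emph{order} $-m$ if $|D^kf|\le C\jb r^{-m-k}$ for $k=1,2,3$. In that case the function
$$
f^\sharp(re^{i\theta})=\tfrac14\left(f''(r)-f'(r)/r\right)\cos\theta
$$
is odd, is $O(\jb r^{-m-2})$, and has local Lipschitz constant $O(\jb r^{-m-3})$.

\begin{lemma}\label{l-averaging}
Let $f$ have order $-m$, and let $g$ be odd with local Lipschitz constant $O(\jb r^{-m-3})$. For $0<h\le1$ put $\Phi=f+h^2g$. Then for $\zeta=re^{i\theta/2}$,
$$
\tfrac12\left(\Phi(\zeta-h)+\Phi(-\zeta-h)\right)=f(r)+h^2\left(\tfrac14\Delta f(r)+f^\sharp(re^{i\theta})\right)+O(h^3\jb r^{-m-3}).
$$
\end{lemma}
\begin{proof}
Since $g$ is odd, it contributes $\frac12h^2(g(\zeta-h)-g(\zeta+h))$, which is an error term. Since $f$ is even, it contributes $\frac12(f(\zeta-h)+f(\zeta+h))$. Up to an error term this is
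$f(r)+\frac12h^2\left(f''(r)\cos^2(\theta/2)+r^{-1}f'(r)\sin^2(\theta/2)\right)$.
\end{proof}

\subsection{The limiting operator}
For a radial function $f(\rho)$ put $\cD f=\frac14\Delta f+\rho f'+2f$.

\begin{lemma}\label{l-super}
There are $s\in(0,1/8)$, a smooth function $Q$ with compact support in $(0,\infty)$ and $0\le Q(\rho)\le1/(64\rho^2)$, and a smooth radial function $f$ of order $-4$ that is comparable to $\jb\rho^{-4}$, such that
$$
(\cD+2s-sQ)f\le0.
$$
\end{lemma}
\begin{proof}
Let $\Gamma=e^{-2\rho^2}$, so that $\cD(\Gamma k)=\frac14\Div(\Gamma\nabla k)$ for radial $k$. Since $\int_\C\rho^{-2}\Gamma=\infty$, we can choose $Q$ with $\int_\C Q\Gamma=3\int_\C\Gamma$. Define a smooth radial function $u$ by
$$
\rho\,\Gamma(\rho)u'(\rho)=4\int_0^\rho(Q(t)-3)\Gamma(t)\,t\,dt,\qquad u(0)=0.
$$
Then $\frac14\Div(\Gamma\nabla u)=(Q-3)\Gamma$. For large $\rho$ the right side of the defining equation is $12\int_\rho^\infty\Gamma(t)t\,dt=3\Gamma(\rho)$, so $u'=3/\rho$. In particular $u'$ is bounded. For small $s$, the function $f_1=\Gamma e^{su}$ therefore satisfies
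$$
(\cD+2s-sQ)f_1=\left(-s+\tfrac14s^2(u')^2\right)f_1<0.
$$
The function $f_2=\jb\rho^{-4}$ satisfies $\cD f_2/f_2\to-2$ at infinity, so $(\cD+2s-sQ)f_2<0$ outside a compact set. Take $f=f_1+\delta f_2$ with $\delta>0$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{t-average}}
A point $w$ with $|w-1|>\ep$ has two preimages $\pm z$ under $F_\la$. Put
$$
\cM\phi(w)=\la^{-2-s}e^{-sq(z)}\,\tfrac12(\phi(z)+\phi(-z)),
$$
and put $\cM\phi(w)=0$ if $|w-1|\le\ep$. The Jacobian of $F_\la$ is at least $2\la^2$, so Lemma~\ref{l-turning} gives $\cL^n(\fc_n^s)\le2\cM^n1_{B_\la}$. It is thus enough to find a bounded continuous function $V>0$ with $\cM V\le(1-s\ep/2)V$.

Let $h=\sqrt\ep$, write $h(w-1)=\rho e^{i\theta}$, and put
$$
g=f^\sharp+sQf\cos\theta,\qquad V(w)=(f+\ep g)(\rho e^{i\theta}).
$$
The function $g$ is as in Lemma~\ref{l-averaging} with $m=4$, and $V(w)=(1+O(\ep))f(\rho)$. The preimages of $w$ satisfy $hz=\pm re^{i\theta/2}$, where
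$$
r=(\rho-h\ep)/\la=\rho+\ep\rho+O(h^3\jb\rho).
$$
Apply Lemma~\ref{l-averaging} and expand at $\rho$. Uniformly in $w$, we get
$$
\tfrac12(V(z)+V(-z))=f+\ep\left(\tfrac14\Delta f+\rho f'+f^\sharp\right)+O(h^3f),
$$
with the right side evaluated at $\rho e^{i\theta}$. Since $Q$ has compact support in $(0,\infty)$, for small $\ep$ we have
$$
q(z)=\frac{\ep r^2(1-\cos\theta)}{32(\ep+r^2)^2}\ge\ep Q(\rho)(1-\cos\theta).
$$
So $\la^{-2-s}e^{-sq(z)}\le1+\ep(2+s-sQ+sQ\cos\theta)+O(\ep^2)$. Multiplying and using Lemma~\ref{l-super},
$$
\cM V\le f+\ep g+\ep(\cD+s-sQ)f+O(h^3f)\le V-s\ep f+O(\ep^{3/2}f).
$$
For small $\ep$ this is at most $(1-s\ep/2)V$. \qed

\section{The limit map}\label{s-G}
In this section we prove Theorem~\ref{t-G}. We extend $G$ continuously by $G(0)=1$, so that $G^k(0)=k$. Here $\cL\phi(w)=\frac12(\phi(z)+\phi(-z))$, where $G(z)=w$. This is the transition operator of the Markov chain $w=z_0,z_1,z_2,\dots$ of random backward orbits, whose expectation we denote by $\E_w$. Put $\Sigma_n=\sum_{k<n}\cL^k$.

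\subsection{Summable oscillations}
\begin{lemma}\label{l-visits}
For each $R$ there are $C,c>0$ with the following property. If $z_1,\dots,z_n\ne0$ satisfy $G(z_k)=z_{k-1}$, and $|z_k|\le R$ for $m$ indices $k\in[0,n]$, then $\fc_n(z_n)\le Ce^{-cm}$.
\end{lemma}
\begin{proof}
Fix an integer $N>R$. If $z_{k+1},\dots,z_{k+N}$ are all real, then $z_k=|z_{k+N}|+N>R$. The backward orbits of length $N$ starting in $\{|z|\le R\}$ form a compact set. So $|z_k|\le R$ implies $\sum_{i=1}^Nq(z_{k+i})\ge c$. Now apply Lemma~\ref{l-turning} with $\la=1$.
\end{proof}

Let $\phi\in C^1_c(\C)$. If $w$ is not a positive integer, then $|\nabla\cL^n\phi(w)|\le\E_w\big(\fc_n(z_n)|\nabla\phi(z_n)|\big)$. By Lemma~\ref{l-visits}, $\sum_n\fc_n(z_n)|\nabla\phi(z_n)|$ is bounded independently of the backward orbit. Integrating along segments, we get
\begin{equation}\label{e-osc}
\sum_{n\ge0}|\cL^n\phi(w)-\cL^n\phi(w')|\le C_\phi|w-w'|\qquad\text{for all }w,w'\in\C.
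\end{equation}

\subsection{Recurrence}
For $f$ of order $-m$ put $u_f(w)=(f+f^\sharp)(w-1)$. Lemma~\ref{l-averaging} with $h=1$ gives
$$
\cL u_f(w)-u_f(w)=\tfrac14\Delta f(w-1)+e_f(w),\qquad e_f=O(\jb w^{-m-3}).
$$
We use this identity for two choices of $f$.

First let $f=\jb r^{-\delta}$ with $0<\delta<1$, and put $\psi_\delta=\jb w^{-2-\delta}$. Since $\Delta f\sim\delta^2r^{-2-\delta}$, there is a non-negative $\phi_\delta\in C_c^1$ with $\psi_\delta\le C(\cL u_f-u_f)+\phi_\delta$. As $u_f$ is bounded,
\begin{equation}\label{e-tail}
\Sigma_n\psi_\delta\le C_\delta+\Sigma_n\phi_\delta.
\end{equation}
We abbreviate $\psi_*=\psi_{1/2}$ and $\phi_*=\phi_{1/2}$.

Next let $f=\log\jb r$, $u=u_f$ and $g=\cL u-u$. Then $g$ is continuous, and
\begin{equation}\label{e-log}
g=O(\jb w^{-3}),\qquad\int g=\frac\pi2,\qquad\E_0u(z_n)=u(0)+\Sigma_ng(0).
\end{equation}
To compute the integral, multiply $f'$ by a cutoff at scale $R$. This gives compactly supported functions $f_R$ of order $0$, uniformly in $R$. Since $\cL$ preserves integrals, $\int e_{f_R}=0$. By dominated convergence $\int e_f=0$, so $\int g=\frac14\int\Delta f=\pi/2$.

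\begin{proposition}\label{p-recurrence}
The map $G$ is conservative, and $\bigcup_nG^n(V)=\C$ for every non-empty open set $V$.
\end{proposition}
\begin{proof}
Suppose that $\Sigma_n\phi_*(0)$ is bounded. Then so is $\Sigma_n\psi_*(0)$, by~\eqref{e-tail}, and hence $z_n\to\infty$ almost surely. But $\E_0u(z_n)$ is then bounded by~\eqref{e-log}, contradicting Fatou's lemma. So $\Sigma_n\phi_*\to\infty$ at $0$, and by~\eqref{e-osc} everywhere. By Hopf's criterion~\cite[\S1.3]{Aa}, $G$ is conservative.

Let $\phi\in C_c^1$ be non-negative, non-zero and supported in $V$. By conservativity $\Sigma_n\phi\to\infty$ almost everywhere on $\{\phi>0\}$. By~\eqref{e-osc} this holds everywhere, so every point has an iterated preimage in $V$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-G}}
\ \partn{1} \emph{Ergodicity.}
By Hurewicz's ratio theorem~\cite[\S2.2]{Aa}, for $\phi\in L^1$ the ratio $\Sigma_n\phi/\Sigma_n\psi_*$ converges almost everywhere to a function $H_\phi$ with $\int_AH_\phi\psi_*=\int_A\phi$ for every invariant set $A$. By~\eqref{e-tail}, $H_{\phi_*}\ge1$. So $\Sigma_n\phi/\Sigma_n\phi_*$ converges almost everywhere. If $\phi\in C_c^1$, then by~\eqref{e-osc} it converges everywhere to a constant $c_\phi$, and therefore $\int_A\phi=c_\phi\int_A\phi_*$. Taking $A=\C$ gives $c_\phi=\int\phi/\int\phi_*$. Hence $1_A$ is constant almost everywhere.

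\partn{2} \emph{Exactness.}
Let $\phi\in C_c^1$ and $\xi_n=\cL^n(\phi-\cL\phi)$. We have $\xi_n(w)=\frac12\sum_{\pm}(\cL^n\phi(w)-\cL^n\phi(\pm z))$. So by~\eqref{e-osc}, $\sum_n|\xi_n|$ is bounded on the unit disc $D$. Decomposing according to the last visit to $D$, for $n>m$ we get
$$
\|\xi_n\|_{L^1}\le\sum_{k\ge m}\int_D|\xi_k|+\int|\xi_m|\prod_{k<n-m}1_{\C\setminus D}\circ G^k.
$$
Almost every orbit enters $D$, so the last term tends to $0$ as $n\to\infty$. Thus $\|\xi_n\|_{L^1}\to0$. By ergodicity and the Hahn--Banach theorem, the functions $\phi-\cL\phi$ are dense among the $L^1$ functions of zero integral. So $\cL^n\to0$ strongly on that space, which is equivalent to exactness~\cite[\S1.3]{Aa}.

\partn{3} \emph{Occupation times.}
Put $a_n=\Sigma_n\phi_*(0)/\int\phi_*$. By part~1, $\Sigma_n\phi/a_n\to\int\phi$ almost everywhere for $\phi\in L^1$, and everywhere for $\phi\in C^1_c$. When this holds with $a_n$ slowly varying, the Darling--Kac theorem~\cite[\S3.7]{Aa} states that $a_n^{-1}\sum_{k<n}\phi\circ G^k$ converges in law to an exponential variable of mean $\int\phi$. It remains to show that $a_n\sim\pi^{-1}\log n$.

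For every $\delta>0$ there is $\phi\in C_c^1$ with $|g-\phi|\le\delta\psi_*$. So~\eqref{e-tail} and~\eqref{e-log} give $\E_0u(z_n)\sim\frac\pi2a_n$. The parallelogram identity gives $\E_0|z_n-1|^2=n+1$. By Jensen's inequality, $a_n\le(\pi^{-1}+o(1))\log n$.

Conversely, let $R=n^{1/2-\delta}$. By~\eqref{e-tail}, the expected number of $k<n$ with $|z_k|\le R$ is at most $C_\delta R^{2+\delta}a_n=o(n)$. So for some $k\in[n/2,n)$ we have $\E_0u(z_k)\ge(1-o(1))\log R$. As $a_n\ge a_k$ and $\delta$ is arbitrary, the lower bound follows. \qed

\section{Exponential mixing for singular suspensions}\label{s-mixing}
In this section we prove Theorem~\ref{t-mixing}. Let $s$ be the exponent of contraction on average, and fix $\alpha>0$ with $\alpha\le s/2$ and $\alpha\le\kappa\alpha_0/(8L)$. Let $\cH$ be the space of $\alpha$-H\"older functions on $\C$ that vanish outside $B$, and let $[\phi]$ be the H\"older constant of $\phi$. For $\xi=a+ib$ with $|a|\le\kappa/2$ put
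$$
\cL_\xi\phi=\cL(e^{-\xi\tau}\phi),\qquad\|\phi\|_b=\|\phi\|_\infty+\jb b^{-\alpha}[\phi].
$$
By (S2), $\|\cL^n(e^{\kappa\tau_n})\|_\infty\le C^n$. So there is $N\ge1$ such that
\begin{equation}\label{e-long}
\|\cL^n1_{\{\tau_n>Nn\}}\|_\infty\le e^{-n}.
\end{equation}

\subsection{Pairing of preimages}
Let $r=|w-w'|$ and $t>0$ satisfy $e^{2Lt}r^{\alpha_0}\le1/2$. Let $z\in B$ be a preimage under $F^n$ of one of the points $w,w'$, with $\tau_n(z)\le t$. By (S1), it continues along the segment $[w,w']$ to a preimage $z'$ of the other point, and
\begin{equation}\label{e-pair}
\begin{gathered}
|z-z'|\le2\fc_n(z)r,\qquad|j_n(z')/j_n(z)-1|\le Ce^{2Lt}r^{\alpha_0},\\
|\tau_n(z')-\tau_n(z)|\le e^{L\tau_n(z)}r.
\end{gathered}
\end{equation}
By uniqueness of lifts, distinct preimages have distinct partners. A partner may lie outside $B$, where the functions of $\cH$ vanish. Every preimage in $B$ that is left unpaired has $\tau_n>t$.

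\begin{lemma}\label{l-DF}
For each $n$ there is $C_n$ such that for all $\phi\in\cH$ and all $\xi$ as above,
$$
[\cL_\xi^n\phi]\le4\|\cL^n(\fc_n^\alpha e^{|a|\tau_n})\|_\infty[\phi]+C_n\jb b^\alpha\|\phi\|_\infty.
$$
\end{lemma}
\begin{proof}
Since $\|\cL_\xi^n\phi\|_\infty\le C^n\|\phi\|_\infty$, it is enough to compare points at a small distance $r$. Pair their preimages using the $t$ with $e^{Lt}=r^{-\alpha_0/4}$. The unpaired preimages contribute at most $C^ne^{-\kappa t/2}\|\phi\|_\infty\le C^nr^\alpha\|\phi\|_\infty$. By~\eqref{e-pair}, a pair contributes at most
$$
j_n(z)e^{|a|\tau_n(z)}\Big(2[\phi]\fc_n(z)^\alpha+C\|\phi\|_\infty\jb b^\alpha e^{\alpha L\tau_n(z)}\Big)r^\alpha.
$$
Sum over the preimages of both points, and use $|a|+\alpha L\le\kappa$.
\end{proof}

In particular $\|\cL_\xi\|_b\le C$. Since each $\cL_\xi\phi(w)$ is holomorphic in $\xi$, the family $\cL_\xi$ of operators on $\cH$ is holomorphic for $|a|<\kappa/2$.

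\subsection{The spectral gap}
For $t\in[0,s]$ put $P(t)=\lim\frac1n\log\|\cL^n(\fc_n^t)\|_\infty$. The limit exists by submultiplicativity. We have $P(s)<0$, and by H\"older's inequality
\begin{equation}\label{e-convex}
P(t)\le(1-t/s)P(0)+(t/s)P(s).
\end{equation}
The unit ball of $\cH$ is compact for $\|\cdot\|_\infty$. So by Lemma~\ref{l-DF} and Hennion's theorem~\cite{He}, the essential spectral radius of $\cL_{ib}$ is at most $e^{P(\alpha)}$. Its eigenvalues have modulus at most~$1$, because it does not increase the $L^1$ norm. As $\cL1$ is bounded and supported in $K$, it is dominated by an element of $\cH$. It follows that $P(0)\le\max\{0,P(\alpha)\}$. If $P(0)$ were positive, this would contradict~\eqref{e-convex}. So $P(0)\le0$, and
\begin{equation}\label{e-moments}
\|\cL^n(\fc_n^\alpha)\|_\infty+\|\cL^n(\fc_n^{2\alpha})\|_\infty\le Ce^{-cn}.
\end{equation}
In particular each $\cL_{ib}$ has essential spectral radius less than~$1$.

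Since $\cL$ preserves integrals, it has an eigenvalue $\zeta$ of modulus~$1$. Let $\phi\ne0$ be an eigenfunction for any such eigenvalue. Then $|\phi|\le\cL|\phi|$ with equal integrals, so $|\phi|=\cL|\phi|$. The open set $\{\phi\ne0\}$ is thus forward invariant. It contains an iterated preimage of $p$, hence $p$, hence $W^u(p)$. Equality in the triangle inequality for $\cL\phi(p)$ forces $\zeta=1$, because $p$ is one of its own preimages. As no eigenfunction vanishes at $p$, the eigenspace is a line, spanned by a probability density $\varrho$. There is no Jordan block, since the powers of $\cL$ are bounded in $L^1$. Hence
\begin{equation}\label{e-gap}
\Big\|\cL^n\phi-\varrho\int\phi\Big\|_\cH\le Ce^{-cn}\|\phi\|_\cH,\qquad\cL^n1\le C\varrho+Ce^{-cn}.
\end{equation}
Since $\cH$ is dense in $L^1(B)$, part~1 of Theorem~\ref{t-mixing} follows.

Choose $n_0$ with $4\|\cL^{n_0}(\fc_{n_0}^\alpha)\|_\infty\le1/2$. Iterating Lemma~\ref{l-DF} and using $\cL^n1\le C$, we get, uniformly in $b$,
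\begin{equation}\label{e-LY}
\|\cL_{ib}^n\phi\|_b\le Ce^{-cn}\|\phi\|_b+C\|\phi\|_\infty.
\end{equation}

\subsection{Non-concentration of slopes}
From now on we assume the hypothesis of part~2. The \emph{slope} of a preimage $z$ of order $n$ is the covector $\ell_n(z)=d\tau_n(z)\circ DF^n(z)^{-1}$.

\begin{lemma}\label{l-slopes}
There are $C,\gamma_0>0$ such that $\|\cL^n1_{\{|\ell_n-v|<r\}}\|_\infty\le Cr^{\gamma_0}$ for every covector $v$, every $n$ and every $r\in[e^{-n},1]$.
\end{lemma}
\begin{proof}
\ \partn{1}
With $z_k=F^{n-k}(z)$ we have $\ell_n(z)=\sum_{k=1}^n\ell_1(z_k)\circ DF^{k-1}(z_{k-1})^{-1}$. Also $|\ell_1|\le e^{L\tau}$. By~\eqref{e-moments},
\begin{equation}\label{e-slopemoment}
\cL^n(|\ell_n|^{2\alpha})\le\sum_{k=1}^n\cL^{k-1}\Big(\fc_{k-1}^{2\alpha}\,\cL\big(e^{2\alpha L\tau}\cL^{n-k}1\big)\Big)\le C.
\end{equation}
Put $v_n(z,v)=v\circ DF^n(z)-d\tau_n(z)$ and $W(v)=(1+|v|)^{-\alpha}$, and define
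$$
W_n(w,v)=\sum_{F^n(z)=w}j_n(z)W(v_n(z,v)).
$$
These functions satisfy
\begin{equation}\label{e-recursion}
W_{n+k}(w,v)=\sum_{F^k(z)=w}j_k(z)W_n(z,v_k(z,v)).
\end{equation}
From $|v|\le|\ell_n|+\fc_n|v_n|$ we get $W(v_n)/W(v)\le\fc_n^\alpha+(1+|\ell_n|)^\alpha W(v_n)$. By~\eqref{e-moments}, \eqref{e-slopemoment} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e-drift}
W_n(w,v)\le C\left(e^{-cn}+W_n(w,v)^{1/2}\right)W(v).
\end{equation}
As $W_n\le\cL^n1\le C$, this gives $W_n\le CW$.

\partn{2}
We claim that $W_n\to0$ uniformly. Put
$$
m(w,v)=\limsup_{n\to\infty,\ (w',v')\to(w,v)}W_n(w',v').
$$
Since $W_n\le CW$, it is enough to show that $m=0$. The function $m$ is upper semicontinuous, and it is bounded by $CW(v)$ and by $C\varrho(w)$. Moreover,
\begin{equation}\label{e-sub}
m(w,v)\le\sum_{F(z)=w}j_1(z)m(z,v_1(z,v)).
\end{equation}
Indeed, in~\eqref{e-recursion} with $k=1$, the preimages with $\tau>t$ contribute at most $Ce^{-\kappa t}$. The others lie in a compact subset of $B^*$, so near $w$ they are given by finitely many inverse branches through preimages of $w$.

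The function $M(w)=\max_vm(w,v)$ is upper semicontinuous, is supported in $K$, and satisfies $M\le\cL M$. For $\phi\in\cH$ with $\phi\ge M$ we get $M\le\lim\cL^n\phi=\varrho\int\phi$. Hence $M\le M_0\varrho$, where $M_0=\int M$. Equality holds almost everywhere, and so everywhere by upper semicontinuity.

Suppose that $M_0>0$. For $w\in W^u(p)$ consider the non-empty set
$$
\mathcal V(w)=\{v\mid m(w,v)=M_0\varrho(w)\}.
$$
Since $m\le CW$, these sets are uniformly bounded for $w$ near $p$. Since $\cL\varrho=\varrho$, \eqref{e-sub} shows that
\begin{equation}\label{e-back}
z\in W^u(p)\setminus\{0\},\ v\in\mathcal V(F(z))\quad\Longrightarrow\quad v_1(z,v)\in\mathcal V(z).
\end{equation}
Each point of $W^u(p)$ has a neighborhood on which there are successive inverse branches $h_n$ of $F^n$, with $h_n\to p$ and $Dh_n\to0$ uniformly. For $w$ in this neighborhood and $v\in\mathcal V(w)$, \eqref{e-back} gives $v=d(\tau_n\circ h_n)(w)+v_n\circ Dh_n(w)$ with $v_n\in\mathcal V(h_n(w))$. So $\mathcal V(w)$ consists of the single covector $v(w)=\lim d(\tau_n\circ h_n)(w)$, and the limit is locally uniform. Thus $v$ is a continuous locally exact form. By~\eqref{e-back} it satisfies $F^*v-v=d\tau$. This contradiction proves the claim.

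\partn{3}
By the claim and~\eqref{e-drift}, $W_n\le W/2$ for some $n$. Then~\eqref{e-recursion} gives $W_k\le Ce^{-ck}$ for all $k$. For $k\le n$ we have
$$
v-\ell_n(z)=\big(v_k(z_k,v)-\ell_{n-k}(z)\big)\circ DF^k(z_k)^{-1}.
$$
Let $\delta>0$ be small. The preimages $z$ with $|v_k(z_k,v)|\le2e^{\delta k}$ have total weight at most $Ce^{\alpha\delta k}\sup W_k\le Ce^{-ck}$. Those with $|\ell_{n-k}(z)|\ge e^{\delta k}$ have weight at most $Ce^{-2\alpha\delta k}$, by~\eqref{e-slopemoment}. Those with $\tau_k(z_k)>Nk$ have weight at most $Ce^{-k}$, by~\eqref{e-long}. By (S1), all the others satisfy $|v-\ell_n(z)|\ge e^{-LNk}$. Take $k=\lfloor\log(1/r)/(LN)\rfloor$.
\end{proof}

\subsection{High frequencies}
\begin{lemma}\label{l-cancel}
There are $\delta_1,c>0$ such that for large $|b|$ and $n=\lfloor\delta_1\log|b|\rfloor$ we have $\|\cL_{ib}^n\phi\|_{L^1}\le|b|^{-c}\|\phi\|_b$.
\end{lemma}
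\begin{proof}
Let $\|\phi\|_b=1$. By~\eqref{e-moments} we can fix $\delta\in(0,1)$ such that $e^{\alpha\delta n}\|\cL^n(\fc_n^\alpha)\|_\infty$ decays exponentially. Put $r=e^{\delta n}/|b|$, and take $\delta_1$ so small that $e^{2LNn}r^{\alpha_0}e^{\delta n}\le e^{-n}$. Cover $K$ by a grid of squares of diameter $r$. On a square $Q$ with center $w_Q$ put
$$
\phi_Q(w)=\sum_{F^n(z)=w_Q}j_n(z)\phi(z)\exp\big(-ib\tau_n(z)-ib\,\ell_n(z)(w-w_Q)\big).
$$
For $w\in Q$, pair the preimages of $w$ and $w_Q$ using $t=Nn$. By~\eqref{e-long}, the unpaired ones have total weight at most $2e^{-n}$. Within a pair, the weights agree up to a factor $1+O(e^{-n})$, and the values of $\phi$ differ by at most $C(|b|r\fc_n)^\alpha$. By (S1), linearizing the phase causes an error of at most $|b|e^{LNn}r^{1+\alpha_0}\le e^{-n}$. Therefore $|\cL_{ib}^n\phi-\phi_Q|\le Ce^{-cn}$ on $Q$.

The mean value of $|\phi_Q|^2$ on $Q$ is at most
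$$
\sum_{z,z'}j_n(z)j_n(z')\min\Big\{1,\frac{Ce^{-\delta n}}{|\ell_n(z)-\ell_n(z')|}\Big\}.
$$
By Lemma~\ref{l-slopes}, the terms with $|\ell_n(z)-\ell_n(z')|<e^{-\delta n/2}$ add up to at most $Ce^{-\gamma_0\delta n/2}$. The other terms add up to at most $Ce^{-\delta n/2}$. The lemma follows.
\end{proof}

\begin{proposition}\label{p-resolvent}
There is $a_0>0$ such that $(1-\cL_\xi)^{-1}$ is meromorphic near the strip $|\Re\xi|\le a_0$, with norm at most $|b|^C$ there for large $|b|$. Its only pole is a simple pole at $0$, with residue $\phi\mapsto\bar\tau^{-1}\varrho\int\phi$.
\end{proposition}
\begin{proof}
\ \partn{1}
Let $|b|$ be large, let $\|\phi\|_b=1$, and put $\psi=\cL_{ib}^n\phi$ with $n$ as in Lemma~\ref{l-cancel}. By~\eqref{e-LY}, $\|\psi\|_b\le C$. By~\eqref{e-gap},
$$
|\cL_{ib}^k\psi|\le\cL^k|\psi|\le C|b|^{-c}+Ce^{-ck}|b|^\alpha.
$$
Applying~\eqref{e-LY} once more, we find $C_1,c>0$ such that $\|\cL_{ib}^m\|_b\le|b|^{-c}$ for all $m\ge C_1\log|b|$.

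Take $m=\lceil2C_1\log|b|\rceil$. The function $\frac1m\log\|\cL_\xi^m\|_b$ is subharmonic on $D(ib,\kappa/2)$. It is at most $C$ on this disc and at most $-c$ on its vertical diameter, with constants independent of $b$. By the two constants theorem, it is at most $-c/2$ at $a+ib$ for $|a|\le a_0$, where $a_0$ is independent of $b$. Summing the Neumann series and using $\|\cL_\xi^k\|_b\le C^k$ for $k<m$ gives the polynomial bound.

\partn{2}
Suppose that $b\ne0$ and that $1$ is in the spectrum of $\cL_{ib}$. Then it is an eigenvalue. Equality in the triangle inequality shows that there is an eigenfunction $\varrho\chi$, with $|\chi|=1$ and $\chi\circ F=e^{-ib\tau}\chi$ on $\{\varrho>0\}$. So $\varrho\chi^k\in L^1$ is fixed by $\cL_{ikb}$ for every $k$. But for large $k$ the powers of $\cL_{ikb}$ tend to $0$ on $\cH$, and hence strongly on $L^1$. This is a contradiction.

Near $\xi=0$, the simple eigenvalue $1$ of $\cL$ continues as $1-\bar\tau\xi+O(\xi^2)$, which gives the pole and its residue. To finish, reduce $a_0$.
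\end{proof}

\subsection{Proof of part~2 of Theorem~\ref{t-mixing}}
For $\phi\in\cH$ put $I(t)=\int\phi(z)\Psi(S^t(z,0))\,dz$. For $\Re\xi>0$ its Laplace transform is
$$
\widehat I(\xi)=\sum_{n\ge0}\int\Psi_\xi\,\cL_\xi^n\phi=\int\Psi_\xi\,(1-\cL_\xi)^{-1}\phi,\qquad\Psi_\xi(z)=\int_0^{\tau(z)}e^{-\xi u}\Psi(z,u)\,du.
$$
By (S2), $e^{\kappa\tau}$ is integrable, so $\xi\mapsto\Psi_\xi\in L^1$ is holomorphic and bounded on the strip. For $f\in C_c^\infty(-1,1)$ and $t\ge1$,
$$
\int f(u)I(t+u)\,du=\frac1{2\pi i}\int_{\Re\xi=a_0}e^{\xi t}\Big(\int e^{\xi u}f(u)\,du\Big)\widehat I(\xi)\,d\xi.
$$
Move the contour to $\Re\xi=-a_0$. By Proposition~\ref{p-resolvent}, for a fixed $k$ this equals
$$
\bar\nu(\Psi)\int\phi\int f+O\big(e^{-a_0t}\|f\|_{C^k}\|\phi\|_\cH\|\Psi\|_\infty\big).
$$
Now convolve $\Phi$ with a product of smooth mollifiers in $z$ and in $u$, at a small scale $r$. This changes $\Phi$ by at most $Cr^\gamma|\Phi|_\gamma$ in $L^1$. The result is a superposition, of total mass $\|\Phi\|_{L^1}$, of products $\phi(z)f(u-u')$ with $u'\ge0$. Apply the last estimate at time $t+u'$ to each of them. The total error is at most $C(r^\gamma+r^{-C}e^{-a_0t})|\Phi|_\gamma\|\Psi\|_\infty$. For large $t$, take $r=e^{-\delta t}$ with $\delta$ small. \qed

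\section{Reduction of the flow to a singular suspension}\label{s-reduction}
In this section we prove Proposition~\ref{p-reduction}. We fix $\la$ close to~$1$, and we write $o(1)$ for a quantity that tends to $0$ uniformly as $X\to X_\la$ in the $C^1$ topology. We never assume that $F$ is $C^1$ close to $F_\la$. Derivatives are compared in the cross section instead.

\subsection{The strong stable foliation}
Let $E$ be the plane field obtained by flowing the tangent spaces of the fibers $\{z\}\times Y$ under $X_\la$. By Subsection~\ref{ss-fields} it is invariant, and it extends continuously to all of $\Lambda_{X_\la}$. Let $\mathcal N^t$ be the cocycle induced by the derivative of the flow on the quotient of the tangent bundle by $E$.

\begin{lemma}\label{l-bunching}
If $\beta$ is small and $t$ is large, then at every point of $\Lambda_{X_\la}$,
\begin{equation}\label{e-bunching}
\|DX_\la^t|_E\|\cdot\max\{1,\|\mathcal N^t\|\}\cdot\max\{1,\|(\mathcal N^t)^{-1}\|\}<1.
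\end{equation}
\end{lemma}
\begin{proof}
The logarithm of the left side is continuous and subadditive. So by~\cite{Sc} it is enough to check that its growth rate is negative for each ergodic measure. For the Dirac mass at $\sing$ the rate is $2\sigma-\eta<0$. For any other ergodic measure, typical orbits return to $\Sigma^u$ with positive frequency. The exponents of $\mathcal N^t$ are then $0$ and those of $DF_\la$ multiplied by this frequency. So it suffices that $\beta|z|^{\eta/\sigma}\|DF_\la(z)\|\la^{-1}\le1/2$ on $B_\la^*$. This holds for small $\beta$, since $\|DF_\la(z)\|\le2+2/|z|$.
\end{proof}

We use the following consequences of~\eqref{e-bunching}; see~\cite{HPS} and~\cite[\S\S3--4]{AM2}. Every $X$ that is $C^1$ close to $X_\la$ has an invariant foliation of $\trapp$ whose leaves are uniformly exponentially contracted. Its tangent bundle $E_X$ is the continuation of $E$. It is continuous, and it depends continuously on $X$ in the $C^1$ topology. If $X$ is $C^2$, then $E_X$ is $C^1$, with bounds that are uniform on $C^2$ bounded sets. (These objects are constructed near the attractor and pulled back to $\trapp$ by the flow.)

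Let $\pi(z,y)=z$ and $\iota(z)=(z,0)\in\Sigma^u$. After translating the coordinate $z$ by $o(1)$, we may assume that $\iota(0)\in W^s_{loc}(\sing_X)$. Let $B'=D(0,2/\ep-1/4)$. On a fixed neighborhood of $\overline{B'}\times\frac34Y$ in $\trapp$, define $\Pi(x)\in\C$ and a small time $\vartheta(x)$ by requiring that $x$ lie on the local leaf of $X^{\vartheta(x)}(\iota\Pi(x))$. On the cross section we have $\Pi=\pi+o(1)$ and $\vartheta=o(1)$. The set
$$
\Sigma=\{x\in B'\times\tfrac34Y\mid\Pi(x)\in B\}
$$
contains the closure of the image of $\hF$ in its interior. Let $\widehat\tau$ be the return time to $\Sigma^u$, and put
$$
F=\Pi\circ\hF\circ\iota,\qquad\tau=\widehat\tau\circ\iota-\vartheta\circ\hF\circ\iota.
$$
By invariance of the foliation, $\Pi\circ\hF=F\circ\Pi$, and
\begin{equation}\label{e-leaf}
X^{\tau_n(z)}(\iota z)\text{ lies on the local leaf of }\iota F^n(z).
\end{equation}

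Every orbit in $\Lambda_{X_\la}$ other than the hyperbolic point $\sing$ crosses the interior of $\Sigma^u$. So for $X$ near $X_\la$, the only non-empty compact invariant subset of $\trapp$ that misses $\Sigma$ is $\{\sing_X\}$. Hence each forward orbit in $\trapp$, and each backward orbit in $\Lambda_X$, either crosses $\Sigma$ infinitely often or converges to $\sing_X$.

\begin{lemma}\label{l-holonomy}
If $X$ is $C^2$, then $(\Pi,\vartheta)$ is a $C^{1+\alpha_0}$ submersion for some $\alpha_0>0$, with bounds that are uniform on $C^2$ bounded sets.
\end{lemma}
\begin{proof}
The foliation is $C^1$ because $E_X$ is. Identify the quotient by $E_X$ with $E_X^\perp\subset\R^d$. For $x,x'$ on the same local leaf, let $H_{x,x'}$ be the derivative of the holonomy between the two quotient spaces, and let $I_{x,x'}$ be the orthogonal projection between them. Along the leaf, $H$ solves a linear differential equation with bounded coefficients. So $\|H_{x,x'}-I_{x,x'}\|\le C\dist(x,x')$. With $x_k=X^k(x)$ and $x'_k=X^k(x')$, invariance gives
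$$
H_{x,x'}=\mathcal N^k(x')^{-1}H_{x_k,x'_k}\mathcal N^k(x).
$$
The two orbits are asymptotic, and~\eqref{e-bunching} is an open condition. So replacing $H_{x_k,x_k'}$ by $I_{x_k,x_k'}$ changes the right side by at most $Ce^{-ck}$. The resulting expression is Lipschitz in $(x,x')$ with constant $C^k$. Optimizing over $k$ shows that $H$ is H\"older. Finally, $D(\Pi,\vartheta)(x)$ is the composition of $H_{x,x'}$, for $x'=X^{\vartheta(x)}(\iota\Pi x)$, with linear maps that are Lipschitz in $x$.
\end{proof}

\subsection{Preimages}
Projecting along leaves also in $\Sigma^s$ gives a factorization $F=g\circ T$. Here $g=G+o(1)$ and $|T|=|T_\la|+o(1)$. Outside any given neighborhood of $0$ we also have $T=T_\la+o(1)$.

\begin{lemma}\label{l-two}
If $F(z)=F(z')$ and $z\ne z'$, then $T(z')=-T(z)+o(1)$. In particular each point has at most two preimages.
\end{lemma}
\begin{proof}
We first show that $T$ is injective. Until they reach $\Sigma^s$, the orbits starting in $\iota(B')$ stay in a tube of width $o(1)$ around the manifold $\{y=0\}$. Local leaves of a fixed size are transverse to this manifold, so they meet the tube in sets of diameter $o(1)$. If $T(z)=T(z')$, then after a small time shift the two orbits lie on a common local leaf near $\Sigma^s$. Flowing backward inside the tube, by continuity they remain on a common local leaf until they reach $\Sigma^u$. So $z=z'$.

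The image of the annulus $\{y=0\}\subset\Sigma^s$ under the second Poincar\'e map is $C^1$ close to a fixed surface transverse to the fibers. Since $E_X$ is close to $E$, the map $g$ is injective on discs of a radius independent of $X$. As $g=G+o(1)$, and $G$ identifies only opposite points, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p-reduction}}
\ \partn{1}
For $x\in\Sigma$, identify the quotient of $T_x\trapp$ by $E_X\oplus\R X=\ker D\Pi$ with the horizontal plane $\C$. Let $A^n(x)$ be the map induced by $D\hF^n(x)$ on these planes, and put $A=A^1$. Then
\begin{equation}\label{e-cohom}
DF^n(\Pi x)=J(\hF^nx)A^n(x)J(x)^{-1},\qquad J=D\Pi|_\C,
\end{equation}
where $J$ and $J^{-1}$ are bounded by constants that may depend on $X$.

When $\pi x$ is outside a given neighborhood of $0$, we have $A(x)=DF_\la(\pi x)+o(1)$. When $\pi x$ is near $0$, the orbit of $x$ spends all but a bounded part of its return time near $\sing$. There the time one map of the quotient cocycle is close to $\diag(e^\sigma,e^\sigma,e^{-\sigma})$. The speed of the flow is bounded above and below on $\Sigma$. Hence, with $C$ independent of $X$,
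\begin{equation}\label{e-nearsing}
|\det A|\ge C^{-1}e^{\sigma\widehat\tau/2},\qquad\|A^{-1}\|\le Ce^{2\sigma\widehat\tau}.
\end{equation}
In particular $|\det A|\ge3/2$ everywhere. Property (S2) follows from~\eqref{e-cohom}, \eqref{e-nearsing} and Lemma~\ref{l-two}.

\partn{2}
Let $t=\tau_n(z)$. The $C^2$ norm of $X^t$ is at most $e^{Ct}$. So on a disc of radius $e^{-Ct}$ around $z$ we have
$$
F^n=\Pi\circ X^t\circ\iota,\qquad\tau_n=t-\vartheta\circ X^t\circ\iota.
$$
By Lemma~\ref{l-holonomy}, these maps have $C^{1+\alpha_0}$ norm at most $e^{Ct}$. By part~1, $\fc_n(z)\le e^{Ct}$. The inverse function theorem gives (S1). The remaining requirements on $(F,\tau)$ are clear from the definitions.

\partn{3}
Let $s$ be given by Theorem~\ref{t-average}, and put
$$
a_n(z)=\sup_{x\in\Sigma,\ \Pi x=z}\frac{\|A^n(x)^{-1}\|^s}{|\det A^n(x)|},\qquad Z_n(X)=\sup_w\sum_{F^n(z)=w}a_n(z).
$$
The sequence $Z_n(X)$ is submultiplicative. By~\eqref{e-nearsing} and $s<1/8$, the function $a_1$ is bounded and tends to $0$ at $0$, uniformly in $X$. So by~\eqref{e-cohom} it is enough to find $n$ such that $Z_n(X)<3/4$ for all $X$ near $X_\la$.

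Choose $n$ such that $\|\cL^n(\fc_n^s)\|_\infty\le1/2$ for $F_\la$. Let $X_i\to X_\la$ and $w_i\to w$. Each $w_i$ has at most $2^n$ backward orbits of length $n$, and after passing to a subsequence they all converge. If one of the $n$ preimages along such an orbit tends to $0$, then the term of that orbit tends to $0$. The other orbits converge to backward orbits of $w$ under $F_\la$, and these limits are distinct by Lemma~\ref{l-two}. Their terms converge to the corresponding terms of $\cL^n(\fc_n^s)(w)$. Hence $\limsup_i Z_n(X_i)\le1/2$. \qed

\section{Eventually onto property}\label{s-onto}
In this section we prove Proposition~\ref{p-onto}. We first fix some absolute constants, then take $\la$ close to~$1$, and finally take $X$ close to $X_\la$.

To use cone fields we replace $F^n$ by $f_n=\pi\circ\hF^n\circ\iota$. Over $\{|z|\ge1\}$, formula (c) of Subsection~\ref{ss-fields} shows that $D\hF$ preserves the family of planes of slope at most~$1$ over the horizontal. So, as long as $|f_k(z)|\ge1$ for $k\le n$,
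\begin{equation}\label{e-pseudo}
f_{n+1}=F_\la(f_n)+o(1),\qquad Df_{n+1}=(DF_\la(f_n)+o(1))Df_n.
\end{equation}
Moreover, we always have $f_n=F^n+o(1)$. All these errors are uniform in $n$.

An arc is \emph{quasi-angular} if its tangent at each point $z$ is parallel to $z(i+t)$ with $|t|\le1/3$. It is \emph{quasi-radial} if its tangent is parallel to $z(1+it)$ with $|t|\le\sqrt\ep/2$. By~\cite[Lemmas~3.1 and~3.2]{BKR}, the quasi-angular cone field is strictly invariant and uniformly expanded by $DF_\la$ on $\{|z|\ge25\}$. The quasi-radial cone field is strictly invariant, with its orientation, and uniformly expanded by $DF_\la^{-1}$ on $\{|z|\ge5/\sqrt\ep\}$. These properties pass to the matrices in~\eqref{e-pseudo}.

\subsection{An orbit in a fixed annulus}
\begin{lemma}\label{l-steer}
There is an absolute constant $R\ge100$ such that $U$ contains a point $z_1$ with $R/3\le|f_n(z_1)|\le51R$ for all $n\ge0$.
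\end{lemma}
\begin{proof}
\ \partn{1}
We may assume that $V$ is connected, so that each $F^n(V)$ is connected. By~\eqref{e-cohom}, $|\det DF^n|\ge c(3/2)^n$. So $F$ cannot be injective on all the sets $F^n(V)$. Hence $U\setminus\{0\}$ contains a path whose endpoints are distinct and have the same image. By Lemma~\ref{l-two}, its image under $T$ joins two nearly opposite points. Its image under $F$ is therefore a loop in $U$ that winds an odd number of times around $D(1,\ep/4)$.

The positive real axis is attracted to the saddle fixed point $p_\la=1+1/\ep$ of $F_\la$. The corresponding fixed point of $\hF$ and its stable hypersurface persist. This hypersurface cuts $\iota(B)$ along an arc from $D(1,\ep/4)$ to $\partial B$, and the loop must meet this arc. Passing to an iterate, we find $z_0\in U$ with $|f_n(z_0)-p_\la|\le1$ for all $n\ge0$.

\partn{2}
Call a \emph{turn} a quasi-angular arc along which the argument varies by $3\pi$. On a turn the modulus varies by a factor of at most $e^\pi<24$. Let $I\subset U$ be a short arc of the circle $\{|z|=|z_0|\}$ starting at $z_0$. Until they contain a turn, the arcs $f_n(I)$ are quasi-angular, lie in $\{|z|\ge p_\la/25\}$, and grow exponentially. So some $f_n$ maps a subarc of $I$ onto a turn in $\{|z|\ge p_\la/25\}$.

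\partn{3}
For large $|z|$ and $\theta=\arg z$ we have $\arg F_\la(z)=2\theta+O(1/|z|)$ and $|F_\la(z)|=\ep+\la|z|+\cos2\theta+O(1/|z|)$. Take $R$ large and $\la$ close to~$1$. If $|f_n|\ge R$ and $\theta=\arg f_n$, then
$$
|\arg f_{n+60}-2^{60}\theta|\le1,\qquad\Big||f_{n+60}|-\la^{60}|f_n|-\sum_{k=1}^{60}\cos2^k\theta\Big|\le1.
$$
For each $\theta_0$, a turn contains a subarc that crosses the sector $|\theta-\theta_0|\le2\pi\cdot2^{-60}$. If the turn lies in $\{|z|\ge R\}$, the image of this subarc after $60$ steps contains a new turn. On the sector, the sum of cosines differs by less than $13$ from its value at $\theta_0$. So it lies in $[47,60]$ if $\theta_0=0$, and in $[-43,-17]$ if $\theta_0=2\pi/3$.

If the current turn lies in $\{|z|\ge2R\}$, use $\theta_0=2\pi/3$. This decreases the largest modulus by at least $16$. Otherwise the turn lies in $\{|z|\le48R\}$, and we use $\theta_0=0$. All the resulting turns lie in $\{|z|\ge R\}$, and from some stage on they lie in $\{|z|\le49R\}$. The corresponding nested subarcs of $I$ have a common point, and it satisfies $R/2\le|f_n|\le50R$ for all large $n$. Take for $z_1$ a high iterate of this point under $F$.
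\end{proof}

\subsection{Proof of Proposition~\ref{p-onto}}
\ \partn{1} \emph{A disc of definite size.}
Let $\mathcal A=\{R/4\le|z|\le52R\}$. By Lemma~\ref{l-visits} there is an absolute $N_0$ such that $\|(DG^{N_0})^{-1}\|\le1/4$ along orbit segments of $G$ in $\mathcal A$. As $F_\la\to G$ in $C^1$ on $\mathcal A$, compactness and~\eqref{e-pseudo} give an absolute $C_0$ such that
$$
\|Df_k(z)Df_n(z)^{-1}\|\le C_02^{-(n-k)/N_0}\qquad(0\le k\le n)
$$
whenever $f_0(z),\dots,f_n(z)\in\mathcal A$. Put $r_0=1/(2C_0)$. Each radius of $D(f_n(z_1),r_0)$ lifts under $f_n$ to a path starting at $z_1$, because the intermediate images have length at most $1/2$ and so cannot leave $\mathcal A$. Thus $f_n$ has an inverse branch on this disc, and for large $n$ its image lies in $U$. Since $F^n=f_n+o(1)$, a degree argument gives $D(f_n(z_1),r_0/2)\subset U$.

\partn{2} \emph{Covering by $G$.}
Let $K_0=\{|w|\le200,\ \Re w\le3/4\}$. Given a disc $D$ and $w\in K_0$, Proposition~\ref{p-recurrence} gives $z\in D$ and $n$ with $G^n(z)=w$. Since $w$ is not a positive integer, this orbit does not meet $0$ before time $n$. So $G^n$ is a local homeomorphism at $z$. Hence $F^n(D)$ contains a fixed neighborhood of $w$ whenever $F$ is uniformly close to $G$ near this orbit. By part~1, $U$ contains one of finitely many discs that can be chosen in advance. By compactness of $K_0$ we get $K_0\subset U$.

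Let $|w|\le100$. If $|w-1|\ge1/2$, then $w$ has a preimage under $F$ close to a preimage under $G$ with $\Re z\le0$. If $|w-1|<1/2$, then all the preimages of $w$ under $F$ have modulus at most $3/4$. So $U$ contains the set in the first assertion, as well as $F(B)\cap\{|w|\le100\}$.

\partn{3} \emph{The region $100\le|w|\le1/(10\ep)$.}
Starting from such a point $w$, repeatedly take a preimage under $F$ close to a preimage under $F_\la$ with $\Re z\ge0$. Each step changes the modulus by at most~$2$, and after two steps the argument stays in $[-\pi/3,\pi/3]$. If $|\arg w|\le\pi/3$ and $100\le|w|\le1/(9\ep)$, then $|w-1|\le|w|-0.45$, so the preimage has modulus at most $|w|-1/4$. The backward orbit thus reaches $\{98\le|z|\le100\}\subset U$. So $w\in U$.

\partn{4} \emph{The second assertion.}
Let $x=x_0,x_1,\dots$ be a backward orbit of $\hF$. If $|\Pi x_n|\le1/(10\ep)$ for some $n$, then $\Pi x_n\in U$ by parts~2 and~3, and so $\Pi x\in U$.

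Otherwise, fix a small $\delta>0$ and a large $n$. Define the maps $f_k$ using the horizontal plane through $x_n$ in place of $\iota$, so that~\eqref{e-pseudo} still holds. Starting at $\pi x_n$, lift under $f_n$ the inward radial segment of length $\delta$ issued from $\pi x$. While the images of the lift under $f_0,\dots,f_n$ stay in $\{|z|\ge1/(11\ep)\}$, they are quasi-radial and point inward, and their lengths grow exponentially as $k$ decreases. Quasi-radial arcs in $B_\la$ have bounded length. So one of these images reaches the circle $\{|z|=1/(11\ep)\}$ before the lift is complete. By part~3, the corresponding point of $\Sigma$ projects into $U$. Its forward iterate $x'$ lying over the radial segment then satisfies $\Pi x'\in U$, and the bound on slopes gives $\dist(x,x')\le2\delta$. Hence $\Pi x\in\overline U$. \qed

\section{The physical measure}\label{s-main}
In this section we prove the Main Theorem. Let $X\in\cO$ be of class $C^2$.

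\subsection{The hypotheses of Theorem~\ref{t-mixing}}
The map $G$ fixes $e^{i\pi/3}$, with eigenvalues of modulus $\sqrt2$. This point continues to a source of $F_\la$, and then to a hyperbolic fixed point of $\hF$. By~\eqref{e-cohom}, the projection $p$ of the latter is a repelling fixed point of $F$. By Proposition~\ref{p-onto}, the iterated preimages of $p$ are dense, and $W^u(p)$ contains $D(0,1/2)$ and $D(2,1/2)$.

Suppose that $v$ is a continuous locally exact form on $W^u(p)$ with $F^*v-v=d\tau$. Let $g_0$ and $g_2$ be primitives of $v$ on these two discs. A small punctured disc around $0$ is mapped by $F$ into $D(1,2\ep)$, and by $F^2$ into $D(2,1/4)$. On this punctured disc $d\tau_2=d(g_2\circ F^2-g_0)$, so $\tau_2$ is bounded. This is impossible, since $\tau\to\infty$ at $0$. In view of Proposition~\ref{p-reduction}, both parts of Theorem~\ref{t-mixing} apply.

\subsection{Proof of part~1}
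For a Lipschitz function $\varphi$ and $m\ge0$, put $\varphi_m(z,u)=\varphi(X^{m+u}(\iota z))$. By~\eqref{e-leaf} and the contraction of leaves,
\begin{equation}\label{e-approx}
|\varphi_{m+t}-\varphi_m\circ S^t|\le Ce^{-cm}\|\varphi\|_{\rm Lip}\qquad\text{for all }t\ge0.
\end{equation}
So $\nu_X(\varphi)=\lim_{m\to\infty}\bar\nu(\varphi_m)$ exists and defines an invariant probability.

By part~1 of Theorem~\ref{t-mixing}, $\bar\nu$ is ergodic and almost every point of $B$ eventually enters $\{\varrho>0\}$. By Birkhoff's theorem and~\eqref{e-approx}, the orbit of $\iota z$ is equidistributed with respect to $\nu_X$ for almost every $z$. This property is constant on the fibers of the $C^1$ submersion $\Pi$. Every orbit in $\trapp$ outside the null set $W^s(\sing_X)$ crosses $\Sigma$. So the property holds almost everywhere in $\trapp$.

Let $\widehat\nu$ be the $\hF$ invariant probability induced by $\nu_X$ on $\Sigma$. Following a typical orbit, we see that $\Pi_*\widehat\nu=\varrho\,dz$. Hence $\Pi(\supp\widehat\nu)\supset\overline{W^u(p)}$. By the contraction of leaves,
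\begin{equation}\label{e-support}
\dist(X^t(x),\supp\nu_X)\le Ce^{-ct}\qquad\text{if }x\in\Sigma\text{ and }\Pi x\in\overline{W^u(p)}.
\end{equation}
Let $x\in\Lambda_X$. If its backward orbit crosses $\Sigma$ infinitely often, then by part~2 of Proposition~\ref{p-onto} we can apply~\eqref{e-support} to each crossing. So $x\in\supp\nu_X$. Otherwise $x\in W^u(\sing_X)$. By the Inclination Lemma, $x=\lim X^{t_i}(\iota z_i)$ with $z_i\to0$ and $t_i\to\infty$. As $0\in W^u(p)$, \eqref{e-support} again gives $x\in\supp\nu_X$. \qed

\subsection{Proof of part~2}
The $d-3$ exponents along $E_X$ are negative. By~\eqref{e-cohom}, the others are $0$, along the flow, and the two exponents of $(F,\varrho\,dz)$ divided by $\bar\tau$. We have
$$
\int\fc_n^s\varrho\le C\int\cL^n(\fc_n^s)\le Ce^{-cn}.
$$
By Jensen's inequality, both exponents of $F$ are positive.

The Jacobian of $F$ with respect to $\varrho\,dz$ is $|\det DF|\,(\varrho\circ F)/\varrho$. Its logarithm is integrable, because $F$ is at most two to one. So the coboundary $\log\varrho\circ F-\log\varrho$ is integrable, and its integral is $0$. By Rokhlin's inequality, the entropy of $F$ is at least $\int\log|\det DF|\,\varrho$. Since $F$ is a factor of $\hF$, Abramov's formula shows that the entropy of $\nu_X$ is at least the sum of its positive exponents. By Ruelle's inequality, equality holds. By~\cite{LeY}, this means that $\nu_X$ has absolutely continuous conditional measures on unstable manifolds. \qed

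\subsection{Proof of part~3}
Let $\varphi$ and $\psi$ have Lipschitz norm~$1$. By~\eqref{e-approx} and the invariance of $\bar\nu$,
$$
\nu_X(\varphi\cdot\psi\circ X^t)-\nu_X(\varphi)\nu_X(\psi)=\bar\nu(\varphi_m\cdot\psi_m\circ S^t)-\bar\nu(\varphi_m)\bar\nu(\psi_m)+O(e^{-cm}).
$$
We apply Theorem~\ref{t-mixing} with $\Psi=\psi_m$ and
$$
\Phi(z,u)=\bar\tau^{-1}\varrho(z)1_{\{0\le u<\tau(z)\}}\varphi_m(z,u).
$$
To estimate the effect on $\Phi$ of a translation of small size $r$, put $t_0=\delta\log(1/r)$. The part of $\Phi$ over $\{\tau>t_0\}$ has $L^1$ norm at most $Ce^{-\kappa t_0/2}$. Within distance $e^{-Ct_0}$ of a point with $\tau\le t_0$, the function $\tau$ is Lipschitz with constant $e^{Ct_0}$. For $u\le t_0+1$, the function $\varphi_m$ is Lipschitz with constant $e^{C(m+t_0)}$. Since $\varrho$ is H\"older, taking $\delta$ small gives $|\Phi|_\gamma\le Ce^{Cm}$ for a fixed $\gamma>0$. The correlation is therefore at most $Ce^{Cm-ct}+Ce^{-cm}$. Take for $m$ a small multiple of $t$. \qed

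\subsection{Proof of part~4}
Let $X_i\to X$ in the $C^2$ topology, and use the subscript $i$ for the objects associated with $X_i$. The constants in (S1), (S2) and~\eqref{e-approx} can be taken independent of $i$. We have $(\Pi_i,\vartheta_i)\to(\Pi,\vartheta)$ uniformly, and hence in $C^1$ by Lemma~\ref{l-holonomy}. So $(F_i,\tau_i)\to(F,\tau)$ in $C^1$ on compact subsets of $B^*$.

Fix $n$ with $\|\cL^n(\fc_n^\alpha)\|_\infty<1/8$. Preimages with long return times contribute uniformly little to this sum, so the same inequality holds for $F_i$ when $i$ is large. Lemma~\ref{l-DF} then gives $[\varrho_i]\le C\|\varrho_i\|_\infty$. Together with $\int\varrho_i=1$, this bounds $\varrho_i$ in $\cH$. Every uniform limit of the $\varrho_i$ is an invariant density for $F$, so $\varrho_i\to\varrho$. For fixed $m$, the integral $\bar\nu(\varphi_m)$ therefore depends continuously on $X$. By~\eqref{e-approx}, so does $\nu_X(\varphi)$. \qed

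\begin{thebibliography}{COSY}

\bibitem[Aa]{Aa} J.~Aaronson, \emph{An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.

\bibitem[ABV]{ABV} J.~Alves, C.~Bonatti, M.~Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, Invent. Math. 140 (2000).

\bibitem[An]{An} M.~Andersson, Stably ergodic endomorphisms with positive Lyapunov exponents, arXiv:2610.17000.

\bibitem[ACS]{ACS} M.~Andersson, P.~Carrasco, R.~Saghin, Non-uniformly hyperbolic endomorphisms, arXiv:2206.08295.

\bibitem[AM1]{AM1} V.~Ara\'ujo, I.~Melbourne, Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor, Ann. Henri Poincar\'e 17 (2016).

\bibitem[AM2]{AM2} V.~Ara\'ujo, I.~Melbourne, Existence and smoothness of the stable foliation for sectional hyperbolic attractors, Bull. London Math. Soc. 49 (2017).

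\bibitem[APPV]{APPV} V.~Ara\'ujo, M.~J.~Pacifico, E.~Pujals, M.~Viana, Singular-hyperbolic attractors are chaotic, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[ArSS]{ASS} V.~Ara\'ujo, L.~Salgado, S.~Sousa, Physical measures for mostly sectional expanding flows, arXiv:2205.04207.

\bibitem[AV]{AV} V.~Ara\'ujo, P.~Varandas, Robust exponential decay of correlations for singular-flows, Comm. Math. Phys. 311 (2012).

\bibitem[BKR]{BKR} R.~Bam\'on, J.~Kiwi, J.~Rivera-Letelier, Wild Lorenz like attractors, arXiv:math/0508045.

\bibitem[BDEG]{BDEG} M.~Barnsley, S.~Demko, J.~Elton, J.~Geronimo, Invariant measures for Markov processes arising from iterated function systems with place-dependent probabilities, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem[BPV]{BPV} C.~Bonatti, A.~Pumari\~no, M.~Viana, Lorenz attractors with arbitrary expanding dimension, C. R. Acad. Sci. Paris 325 (1997).

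\bibitem[Br]{Br} A.~Brown, Smoothness of stable holonomies inside center-stable manifolds, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[BE]{BE} O.~Butterley, P.~Eslami, Exponential mixing for skew products with discontinuities, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[COSY]{COSY} P.~Carrasco, D.~Obata, R.~Saghin, J.~Yang, Expanding on average diffeomorphisms, arXiv:2610.25559.

\bibitem[D]{D} D.~Dolgopyat, On decay of correlations in Anosov flows, Ann. of Math. 147 (1998).

\bibitem[Gu]{Gu} Y.~Guivarc'h, Produits de matrices al\'eatoires et applications aux propri\'et\'es g\'eom\'etriques des sous-groupes du groupe lin\'eaire, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[He]{He} H.~Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, Proc. Amer. Math. Soc. 118 (1993).

\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh, M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

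\bibitem[HKO]{HKO} S.~Hittmeyer, B.~Krauskopf, H.~Osinga, Interacting global invariant sets in a planar map model of wild chaos, SIAM J. Appl. Dyn. Syst. 12 (2013).

\bibitem[KR]{KR} G.~Kallianpur, H.~Robbins, Ergodic property of the Brownian motion process, Proc. Nat. Acad. Sci. USA 39 (1953).

\bibitem[LeY]{LeY} F.~Ledrappier, L.-S.~Young, The metric entropy of diffeomorphisms I, Ann. of Math. 122 (1985).

\bibitem[LY]{LY} R.~Leplaideur, D.~Yang, SRB measures for higher dimensional singular partially hyperbolic attractors, Ann. Inst. Fourier 67 (2017).

\bibitem[LP]{LP} C.~Lizana, E.~Pujals, Robust transitivity for endomorphisms, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem[L]{L} E.~Lorenz, Deterministic nonperiodic flow, J. Atmos. Sci. 20 (1963).

\bibitem[PSV]{PSV} G.~Papanicolaou, D.~Stroock, S.~Varadhan, Martingale approach to some limit theorems, Duke Univ. Math. Ser. III (1977).

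\bibitem[Sc]{Sc} S.~Schreiber, On growth rates of subadditive functions for semiflows, J. Differential Equations 148 (1998).

\bibitem[Ts1]{Ts1} M.~Tsujii, Decay of correlations in suspension semi-flows of angle-multiplying maps, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem[Ts2]{Ts2} M.~Tsujii, Virtually expanding dynamics, Kyushu J. Math. 77 (2023).

\bibitem[Tu]{Tu} W.~Tucker, A rigorous ODE solver and Smale's 14th problem, Found. Comput. Math. 2 (2002).

\bibitem[TS]{TS} D.~Turaev, L.~Shil'nikov, An example of a wild strange attractor, Sb. Math. 189 (1998).

\end{thebibliography}
\end{document}
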